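\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Simplicity of the singular spectrum for the Anderson model with arbitrary disorder and delocalization of solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the spectral multiplicity of the Anderson model on $\Z^d$, $d\ge2$. When the potential has an absolutely continuous law, Simon showed that the eigenvalues are almost surely simple, and Jak\v{s}i\'c and Last extended this to the whole singular spectrum. We remove the hypothesis on the law. The singular spectrum is almost surely simple for every non-constant i.i.d.\ potential, including the Bernoulli potential, at all energies and at every strength of disorder. No localization, Wegner or Minami estimate is used. Instead, we reduce the problem to bounds on the zero sets of solutions of the eigenvalue equation, which we prove for all energies simultaneously.
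\end{abstract}

\section{Introduction}

The Anderson model is the discrete Laplacian on $\Z^d$ perturbed by a random potential. In one dimension the singular spectrum of a Schr\"odinger operator is simple whatever the potential is (see~\cite{SimonKG}). In higher dimensions this is false, since a symmetric potential can have multiple eigenvalues. One expects disorder to destroy all such coincidences.

This expectation is a theorem when the single-site law is absolutely continuous. Simon~\cite{Simon} proved that the point spectrum is then simple, and Jak\v{s}i\'c and Last~\cite{JL06} proved that the entire singular spectrum is simple. Both arguments average over the value of the potential at one site. Such averaging is not available for a potential that takes only two values. For this reason even localization near the spectral edge for the Bernoulli model in $d\geq 2$ came much later than for smooth disorder~\cite{DS,LZ,LLZ}.

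Our first aim is to prove the theorem of Jak\v{s}i\'c and Last with no regularity assumption. We follow a plan that Eldan, R\'acz and Schramm~\cite{ERS} used for Braess's paradox in random graphs. They computed the effect of one local change on an eigenvalue in terms of the entries of the eigenvector, and then showed that a constant fraction of those entries are not negligible. Our second aim is to supply the statement of this last kind that the lattice problem requires.

\subsection{The simplicity question and our results}

Fix $d\ge2$ and let $V=(V_x)_{x\in\Z^d}$ be independent real random variables. The operator
\[
(H\psi)(x)=\sum_{y\sim x}\psi(y)+V_x\psi(x)
\]
is self-adjoint in $\ell^2(\Z^d)$, on the domain of multiplication by $V$. We say that its \emph{singular spectrum is simple} if the restriction of $H$ to the sum of its pure point and singular continuous subspaces has a cyclic vector. In that case every eigenspace is one-dimensional.

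\begin{question}\label{q}
Let the $V_x$ be i.i.d.\ and not constant, for instance Bernoulli. Are the eigenvalues of $H$ almost surely simple? Is the singular spectrum almost surely simple?
\end{question}

The partial answers known to us for laws without a density concern eigenvalues in a region of localization. There Klein and Molchanov~\cite{KM} showed how to derive simplicity from Minami's estimate. Combes, Germinet and Klein~\cite{CGK} extended this to $\alpha$-H\"older continuous laws, obtaining multiplicity at most $1/\alpha$, and hence simplicity if $\alpha>1/2$. Imbrie~\cite{Imbrie} proved bounds on level spacings at large disorder for discrete laws with a large number of values. None of these results covers Bernoulli potentials.

We answer both parts of Question~\ref{q} affirmatively. Our only assumption, in force throughout, is that for some $q\in(0,1)$,
\begin{equation}\label{eq:atom}
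\P(V_x=a)\le 1-q\qquad\text{for all }x\in\Z^d\text{ and }a\in\R .
\end{equation}

\begin{theorem}\label{thm:main}
Almost surely, the singular spectrum of $H$ is simple.
\end{theorem}

\begin{corollary}
Let $V_x=\lambda\xi_x$, where $\lambda\neq0$ and the $\xi_x$ are i.i.d.\ and not constant. Almost surely every eigenvalue of $H$ is simple. In particular, this holds for the localized states of the Bernoulli model found in~\cite{DS,LZ,Li,LLZ}.
\end{corollary}

The same method shows that the singular spectrum moves with the realization. Let $\mu_{xy}(\Delta)=\langle\delta_x,\one_\Delta(H)\delta_y\rangle$. Fix weights $\pi_x>0$ with sum $1$ and put $\mu=\sum_x\pi_x\mu_{xx}$. Then $\mu(\Delta)=0$ if and only if $\one_\Delta(H)=0$. Write $\mu_s$ for the singular part of $\mu$.

\begin{theorem}\label{thm:mutual}
For every deterministic finite Borel measure $\nu$ on $\R$, almost surely $\mu_s\perp\nu$. Hence the singular parts for two independent samples of $V$ are almost surely mutually singular.
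\end{theorem}

For absolutely continuous laws this follows from spectral averaging (see~\cite{JL00}). For one-dimensional ergodic operators, mutual singularity goes back to Deift and Simon~\cite{DeS}.

\begin{remark}
We assume neither stationarity nor boundedness. One may add any deterministic potential, or let the amplitude of the disorder decay at any rate. For example, a confining potential plus an arbitrarily weak Bernoulli perturbation has only simple eigenvalues, almost surely.
\end{remark}

\begin{remark}
For absolutely continuous laws it is also known that $\delta_0$ is itself a cyclic vector for the singular part~\cite{Simon,JL06}. We do not prove this under~\eqref{eq:atom}, and we obtain no lower bound on level spacings.
\end{remark}

\subsection{Delocalization of solutions}

By a \emph{solution} we mean a function $\psi:\Z^d\to\R$ that satisfies $H\psi=E\psi$ pointwise for some $E\in\R$. No growth condition is imposed. Let $Q_R=[-R,R]^d\cap\Z^d$ for integers $R\geq 0$.

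Without disorder, solutions can be very thin. If $d=2$ and $V=0$, then $(-1)^{x_1}\one_{\{x_1=x_2\}}$ is a solution. Lower bounds on the number of sites where a solution is not too small are called discrete unique continuation principles. They were proved for harmonic functions on $\Z^2$ in~\cite{BLMS}, for Bernoulli potentials on $\Z^2$ in~\cite{DS,Li}, for bounded potentials on $\Z^3$ in~\cite{LZ}, and recently for Bernoulli potentials in all dimensions in~\cite{LLZ}. Those estimates are quantitative. We only need to know whether a value is zero, but we need a positive proportion of the sites and all energies at once. This is the lattice form of the delocalization in~\cite{ERS,RV}, and we prove it from scratch.

We also need to control where the zeros lie. Consider the $d$ \emph{directions}
\[
e_1-e_2,\quad e_1+e_2,\quad e_1+e_3,\quad\dots,\quad e_1+e_d .
\]
For a direction $w$, a site $y$ and an integer $B\geq 1$, define the \emph{segment}
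\[
X_{w,B}(y)=\{y-e_1-iw:\ 0\le i<B\}.
\]
Given parameters $k,\eps,R$, put $B=2\lceil\eps R\rceil$. We say that $y\in Q_R$ is \emph{exposed} to a set $T\subset\Z^d$ if $|X_{w,B}(y)\cap T|\ge k$ for some direction $w$.

\begin{theorem}\label{thm:deloc}
There is $c=c(d,q)>0$ such that the following hold.
\begin{enumerate}
\item[(a)] Almost surely, for every $r$ there is $R_0$ such that for all $R\ge R_0$, every solution that is not identically zero on $Q_r$ is nonzero at $c|Q_R|$ or more sites of $Q_R$.
\item[(b)] For every $\gamma\in(0,1)$ there are $k\geq 1$ and $\eps\in(0,1/16]$ with this property. Almost surely, for all large $R$, every solution $\psi$ has at most $\gamma|Q_R|$ zeros in $Q_R$ that are exposed to $\supp\psi$.
\end{enumerate}
\end{theorem}

\begin{remark}
The word ``exposed'' cannot be dropped from (b). For any potential, Cauchy data supported at a single site generate a solution that vanishes outside a double cone.
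\end{remark}

\subsection{Approach}

\subsubsection{Multiplicity}

Suppose that $E$ is an eigenvalue of multiplicity $m\ge2$, and change the potential at a site $x$ where some eigenfunction is nonzero. The eigenfunctions that vanish at $x$ survive, and the multiplicity of $E$ becomes $m-1$. The Aronszajn--Donoghue theorem, which also underlies~\cite{Simon,JL06}, extends this observation to the singular continuous spectrum.

On the other hand, a measurable function of independent variables is almost unaffected by resampling one distant variable. If $m$ is finite, the two facts are compatible only when a distant site is unlikely to be in the support of the eigenfunctions. This contradicts Theorem~\ref{thm:deloc}(a).

If $m=\infty$, the multiplicity does not change. In this case we use the zero that the change creates at $x$. We show that it is exposed for a positive proportion of the sites $x$, which contradicts Theorem~\ref{thm:deloc}(b).

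\subsubsection{Delocalization}

In~\cite{ERS}, an eigenvector with too many small entries comes from a low-dimensional family of candidates and must satisfy many independent equations. A Littlewood--Offord estimate shows that each equation is unlikely to hold, and a union bound finishes the proof.

On the lattice, diagonal segments provide the independent equations. Summing the eigenvalue equation along $X_{w,B}(y)$ writes $\psi(y)$ as a linear form in the potentials on that segment, with coefficients $\pm\psi(x)$. This device comes from~\cite{BLMS,DS}, and was developed further in~\cite{Li}. The candidates are the Cauchy data on two layers. In place of a net, we track the subspace of data that satisfy the equations seen so far. Its dimension can drop only a limited number of times, and only polynomially many energies need separate treatment.

\subsection{Further notation}

A \emph{line} in direction $w$ is a set $x+\Z w$, and a \emph{layer} is a set $\{x:x_1=a\}$. A prime marks an object associated with a second potential $V'$. We write $V^x$ for the potential obtained by replacing $V_x$ with an independent copy. It has the same law as $V$, and $\P(V^x\ne V\mid V)\ge q$. The letter $C$ denotes constants that do not depend on $R$.

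\section{Preliminaries: the spectral density matrix}

Let $I_n(E)$ be the half-open dyadic interval of length $2^{-n}$ that contains $E$.

\begin{definition}\label{def:sing}
The set $\Sigma=\Sigma(V)$ consists of the energies $E$ with the following properties.
\begin{enumerate}
\item We have $2^n\mu(I_n(E))\to\infty$.
\item All the limits $M_{xy}(E)=\lim_n\mu_{xy}(I_n(E))/\mu(I_n(E))$ exist.
\item The real symmetric matrix $M=M(E)$ is positive semidefinite, $\sum_x\pi_xM_{xx}=1$, and every column of $M$ is a solution with energy $E$.
\end{enumerate}
\end{definition}

For $E\in\Sigma$, let $F=F(E)$ be the linear span of the columns of $M$. Put $m=\dim F\in\{1,2,\dots,\infty\}$ and $S=\{x:M_{xx}>0\}$. For $x\in S$ define
\[
M^x_{yz}=M_{yz}-\frac{M_{yx}M_{xz}}{M_{xx}},\qquad S^x=\{y:M^x_{yy}>0\},\qquad \kappa_x=\sum_y\pi_yM^x_{yy},
\]
and let $\kappa=\inf_{x\in S}\kappa_x\in[0,1]$. Let $P_x$ be the orthogonal projection onto the cyclic subspace of $\delta_x$ for $H$. The next proposition collects routine facts, and is proved in Appendix~\ref{app}.

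\begin{proposition}\label{prop:basic}
The following hold for every potential.
\begin{enumerate}
\item The set $\Sigma$ is Lebesgue-null, $\mu_s=\mu|_\Sigma$, and $d\mu_{xy}=M_{xy}\,d\mu$ on $\Sigma$. The set $\{(V,E):E\in\Sigma(V)\}$ and the entries of $M$ are jointly Borel. For every bounded Borel $g$, the vector $g(V,H)\delta_y$ is a Borel function of $V$.
\item If $m=1$ for $\mu_s$-almost every $E$, then the singular spectrum is simple.
\item The set $S$ is the union of the supports of the elements of $F$. For $x\in S$, the set $S^x$ is the union of the supports of those $\psi\in F$ with $\psi(x)=0$, and $M^x$ has rank $m-1$. If $m\ge2$ then $\kappa>0$.
\item If $\Delta\subset\{E\in\Sigma:x\in S\}$ is Borel, then
\[
\langle\delta_y,(1-P_x)\one_\Delta(H)\delta_z\rangle=\int_\Delta M^x_{yz}\,d\mu .
\]
\end{enumerate}
\end{proposition}

We average over both the potential and the energy by means of the finite measure
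\[
\M[g]=\E\int_{\Sigma(V)}g(V,E)\,d\mu(E).
\]
Two elementary lemmas will also be needed.

\begin{lemma}\label{lem:resample}
If $f$ is a bounded Borel function of $V$ with values in a separable Hilbert space, then $\E\|f(V)-f(V^x)\|^2\to0$ as $|x|\to\infty$.
\end{lemma}

\begin{proof}
Let $f_r$ be the conditional expectation of $f$ given the potential in $Q_r$. For $x\notin Q_r$ the quantity in question is at most $4\E\|f-f_r\|^2$. This tends to $0$ as $r\to\infty$, by martingale convergence.
\end{proof}

\begin{lemma}\label{lem:LW}
For every finite $T\subset\Z^d$ there is a direction in which at least $\frac12|T|^{1-1/d}$ lines meet $T$.
\end{lemma}

\begin{proof}
The $d$ directions form a basis of a sublattice of index $2$. One of its cosets contains a set $T_0\subset T$ with $|T_0|\geq|T|/2$. In this basis, the Loomis--Whitney inequality~\cite{LW} says that $|T_0|^{d-1}$ is at most the product, over the directions, of the number of lines meeting $T_0$.
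\end{proof}

\section{From multiplicity to delocalization of solutions}

In this section we deduce Theorems~\ref{thm:main} and~\ref{thm:mutual} from Theorem~\ref{thm:deloc}. Given $k,\eps,R$ and $E\in\Sigma$, define
\[
Z_R=\{y\in Q_R\setminus S:\ y\text{ is exposed to }S\},\qquad
G_R=\{y\in Q_R\cap S:\ y\text{ is exposed to }S^y\}.
\]
The effect of resampling one site is summarized by the following proposition.

\begin{proposition}\label{prop:resample}
\begin{enumerate}
\item[(i)] For each integer $j\ge2$, we have $\M[\kappa\one_{\{m=j,\ x\in S\}}]\to0$ as $|x|\to\infty$.
\item[(ii)] For all $k,\eps,R$ and $y\in Q_R$, we have $q\,\M[\kappa\one_{\{y\in G_R\}}]\le\M[\one_{\{y\in Z_R\}}]$.
\end{enumerate}
\end{proposition}

To make use of (ii) we need $G_R$ to be large. Let $c$ be the constant of Theorem~\ref{thm:deloc}, and put $c_1=3^{-d}c/(2d)$.

\begin{lemma}\label{lem:G}
Let $\gamma,k,\eps$ be as in Theorem~\ref{thm:deloc}(b). Almost surely, for every $E\in\Sigma$ with $m=\infty$,
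\[
\liminf_{R\to\infty}|G_R|/|Q_R|\ge c_1-\gamma .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:basic}, it suffices to show that $\M[\kappa\one_{\{m=j\}}]=0$ for every $j\in\{2,3,\dots,\infty\}$.

Let $j$ be finite. Since $S$ contains the support of a nonzero solution, Theorem~\ref{thm:deloc}(a) gives $\liminf_R|S\cap Q_R|/|Q_R|\ge c$ almost everywhere. Average Proposition~\ref{prop:resample}(i) over $x\in Q_R$ and apply Fatou's lemma. We get $c\,\M[\kappa\one_{\{m=j\}}]\le0$.

Now let $j=\infty$. Take $\gamma\in(0,c_1/2)$, with the corresponding $k$ and $\eps$. A real vector space is not a finite union of proper subspaces, so some $\psi\in F$ has $\supp\psi\cap Q_{2R}=S\cap Q_{2R}$. For large $R$, the segments of the sites of $Q_R$ lie in $Q_{2R}$, so every site of $Z_R$ is a zero of $\psi$ exposed to $\supp\psi$. By Theorem~\ref{thm:deloc}(b), $\limsup_R|Z_R|/|Q_R|\le\gamma$ almost everywhere. Average Proposition~\ref{prop:resample}(ii) over $y\in Q_R$, and use Lemma~\ref{lem:G} and Fatou's lemma on both sides. This yields
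\[
\tfrac12\,qc_1\,\M[\kappa\one_{\{m=\infty\}}]\le\gamma .
\]
Letting $\gamma\to0$ completes the proof.
\end{proof}

Proposition~\ref{prop:resample} rests on a deterministic lemma. We use the Aronszajn--Donoghue theorem~\cite[Chapter 12]{SimonTI} in the following form. If $H'=H+t\langle\varphi,\cdot\rangle\varphi$ with $t\ne0$ real, then the singular parts of the spectral measures of $\varphi$ for $H$ and for $H'$ are mutually singular.

\begin{lemma}\label{lem:rankone}
Let $V$ and $V'$ differ at the site $x$ and nowhere else. Then $P_x'=P_x$, and $H'=H$ on the range of $1-P_x$. Moreover, the set $\{E\in\Sigma:x\in S\}$ has a Borel subset $\Delta_x$ of full $\mu$-measure on which
\[
d\mu'_{yz}=M^x_{yz}\,d\mu\quad\text{for all }y,z,\qquad d\mu'=\kappa_x\,d\mu .
\]
In particular, for $\mu'$-almost every $E\in\Delta_x$ we have $E\in\Sigma'$, $m'=m-1$ and $S'=S^x$.
\end{lemma}

\begin{proof}
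The range of $P_x$ reduces $H$ and contains $\delta_x$. Therefore it reduces $H'$, and the two operators agree on its complement. This gives $P'_x\le P_x$, and equality follows by symmetry.

By the Aronszajn--Donoghue theorem, there is a Lebesgue-null Borel set $N$ that carries the singular part of $\mu_{xx}$ and has $\mu'_{xx}(N)=0$. Put $\Delta_x=N\cap\{E\in\Sigma:x\in S\}$. Since $d\mu_{xx}=M_{xx}\,d\mu$ on the null set $\Sigma$, this subset has full $\mu$-measure. For Borel $\Delta\subset\Delta_x$ we have $\one_\Delta(H')P_x=0$, and so
\[
\one_\Delta(H')=(1-P_x)\one_\Delta(H')=(1-P_x)\one_\Delta(H).
\]
Part 4 of Proposition~\ref{prop:basic} now gives both formulas. Finally, $\Delta_x$ is Lebesgue-null, so $\mu'$-almost all of it lies in $\Sigma'$, and there $M'=M^x/\kappa_x$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:resample}]
(i) Let $\Pi(V)$ be the spectral projection of $H$ on the set $\{E\in\Sigma:m=j\}$. Suppose that $V'$ differs from $V$ exactly at $x$. Put $\Delta=\Delta_x\cap\{m=j\}$ and
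\[
K=(1-P_x)\one_\Delta(H)=(1-P_x)\one_\Delta(H').
\]
This is an orthogonal projection, and $K\Pi(V)=K$. By Lemma~\ref{lem:rankone}, $m'=j-1$ for $\mu'$-almost every $E\in\Delta$, so $K\Pi(V')=0$. Hence $K=K(\Pi(V)-\Pi(V'))$, and
\[
\int_\Sigma\kappa\one_{\{m=j,\ x\in S\}}\,d\mu\le\int_\Delta\kappa_x\,d\mu=\sum_y\pi_y\|K\delta_y\|^2\le\sum_y\pi_y\|(\Pi(V)-\Pi(V'))\delta_y\|^2 .
\]
Apply this with $V'=V^x$ on the event $V^x\ne V$, and take expectations. With $f(V)=(\sqrt{\pi_y}\,\Pi(V)\delta_y)_{y\in\Z^d}$, we obtain
\[
q\,\M[\kappa\one_{\{m=j,\ x\in S\}}]\le\E\|f(V)-f(V^x)\|^2 .
\]
The right side tends to $0$ by Lemma~\ref{lem:resample}.

(ii) Suppose that $V'$ differs from $V$ exactly at $y$. For $\mu'$-almost every $E\in\Delta_y$ we have $S'=S^y$, and $y\notin S^y$. For such $E$, if $y\in G_R$ then $y\in Z'_R$. Therefore
\[
\mu'\{E\in\Sigma':y\in Z'_R\}\ge\int_{\Delta_y}\kappa_y\one_{\{y\in G_R\}}\,d\mu\ge\int_\Sigma\kappa\one_{\{y\in G_R\}}\,d\mu .
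\]
Apply this with $V'=V^y$ on the event $V^y\neq V$. Taking expectations gives the claim, because $V^y$ has the law of $V$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:G}]
Fix $V$ for which both parts of Theorem~\ref{thm:deloc} hold, and $E\in\Sigma$ with $m=\infty$. Call two sites of $S$ equivalent if evaluation at the one and evaluation at the other are proportional functionals on $F$. By Proposition~\ref{prop:basic}, $S^y$ is obtained from $S$ by removing the class of $y$. Put $c'=3^{-d}c$, and choose $\eta>0$ with $6d\eta^{1/d}/\eps\le c'/4$.

\textbf{Step 1:} We find a solution that lives on small classes. Fix a subspace $F_0\subset F$ of finite dimension larger than $1/\eta$. Fix $r$ such that no nonzero element of $F_0$ vanishes identically on $Q_r$, and let $R$ be large. Fewer than $1/\eta$ classes have more than $\eta|Q_R|$ points in $Q_R$, and vanishing on a class is a single linear condition. So some nonzero $\psi\in F_0$ vanishes on all of these classes. Put $T=\supp\psi\cap Q_{\lfloor R/2\rfloor}$. By Theorem~\ref{thm:deloc}(a), $|T|\ge c'|Q_R|$.

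\textbf{Step 2:} We find many blocks on which $T$ is not concentrated in one class. Let $b=\lceil\eps R\rceil$. Cut every line, in each of the $d$ directions, into blocks of $b$ consecutive points, and keep the blocks that meet $T$. These lie in $Q_R$, so there are at most $d|Q_R|/b$ of them. Call a block \emph{mixed} if, for every class, it has at least $k$ points of $T$ outside that class. To each of the other blocks assign a \emph{color}, namely a class containing all but fewer than $k$ of its points of $T$.

At most $kd|Q_R|/b=o(|Q_R|)$ points of $T$ lie in a colored block whose color is not their own class. For a class $\Gamma$, let $T_\Gamma$ consist of the points of $T\cap\Gamma$ all of whose $d$ blocks have color $\Gamma$. Then $|T_\Gamma|\le\eta|Q_R|$. By Lemma~\ref{lem:LW}, the number of blocks of color $\Gamma$ is at least
\[
\tfrac12|T_\Gamma|^{1-1/d}\ge\tfrac12|T_\Gamma|\,(\eta|Q_R|)^{-1/d}.
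\]
Summing over $\Gamma$, we get
\[
\sum_\Gamma|T_\Gamma|\le2\eta^{1/d}(2R+1)\frac{d|Q_R|}{b}\le\frac{c'}4|Q_R| .
\]
Every remaining point of $T$ lies in a mixed block. So for large $R$ the mixed blocks cover at least $c'|Q_R|/2$ points, and in some direction $w$ there are at least $c_1|Q_R|/b$ of them.

\textbf{Step 3:} Translate each mixed block in direction $w$ by $e_1+(b-1)w$. The translates are disjoint and lie in $Q_R$, and together they contain at least $c_1|Q_R|$ sites. If $y$ belongs to a translate, then $X_{w,2b}(y)$ contains the original block. In particular, $y$ is exposed to $\supp\psi$. By Theorem~\ref{thm:deloc}(b), all but $\gamma|Q_R|$ of these sites have $\psi(y)\ne0$, and so lie in $S$. For such a site $y$, the block contains at least $k$ points of $S$ outside the class of $y$. Thus $y\in G_R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mutual}]
We may assume that $\nu$ is singular. Let $A(V)$ be the set of $E$ at which $\mu(I_n(E))/\nu(I_n(E))$ has a finite positive limit. For $\nu$-almost every $E$, the limit exists and equals the density of the part of $\mu$ that is absolutely continuous with respect to $\nu$. Hence $\nu|_{A(V)}\ll\mu_s$, and it suffices to prove that $\nu(A(V))=0$ almost surely.

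In proving Theorem~\ref{thm:main} we saw that almost surely $m=1$ for $\mu_s$-almost every $E$. Fix such a $V$, and let $V'$ differ from it exactly at $x$. Since $\kappa_x=0$ when $m=1$, Lemma~\ref{lem:rankone} gives $\mu'(\Delta_x)=0$. Thus $\nu(\Delta_x\cap A(V'))=0$, and
\[
\nu\{E\in A(V)\cap\Sigma:x\in S\}=\nu(A(V)\cap\Delta_x)\le\nu(A(V)\setminus A(V')).
\]
Apply Lemma~\ref{lem:resample} to $f(V)=\one_{A(V)}\in L^2(\nu)$. As before, it follows that the expectation of the left side tends to $0$ as $|x|\to\infty$. Averaging over $x\in Q_R$ and using Theorem~\ref{thm:deloc}(a) and Fatou's lemma, we get $c\,\E\,\nu(A(V))\le0$. For two independent samples, condition on one of them.
\end{proof}

\section{Delocalization of solutions}

It remains to prove Theorem~\ref{thm:deloc}. Both of its parts follow from one small ball estimate, which we establish first.

\subsection{Small ball estimates along segments}

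Let $X$ be a finite set of sites, and let $(c_x)_{x\in X}$ be real numbers, at least $k\geq1$ of which are nonzero. For a universal constant $C_0$,
\begin{equation}\label{eq:LO}
\sup_{a\in\R}\P\Big(\sum_{x\in X}c_xV_x=a\Big)\le\theta_k:=\min\Big\{1-q,\ \frac{C_0}{\sqrt{qk}}\Big\}.
\end{equation}
The first bound follows from~\eqref{eq:atom} by conditioning on all variables but one. The second is the Kolmogorov--Rogozin inequality~\cite{Rogozin}, in the limit where the lengths of the intervals tend to zero.

Fix an integer $a$ and a finite subset $I$ of the two layers $\{x_1\in\{a-1,a\}\}$. For $E\in\R$ and $u\in\R^I$, there is a unique function $\psi_{E,u}$ on $\{x_1\ge a-1\}$ that equals $u$ on $I$, vanishes on the rest of the two layers, and satisfies the eigenvalue equation at all $x$ with $x_1\ge a$. It is found by solving the equation at $x$ for the value at $x+e_1$. In this recursion, the value at a site $y$ with $y_1\geq a$ involves only those initial data whose last $d-1$ coordinates are within $y_1-a$ of those of $y$.

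\begin{lemma}\label{lem:central}
Fix a direction $w$, and positive integers $B,t,k$ and $\ell\ge s\ge|I|$. Let $Y$ be a finite subset of $\{y:a+B\le y_1\le a+t\}$ whose segments $X(y)=X_{w,B}(y)$ are pairwise disjoint. Consider the event that for some $E\in\R$ and $u\in\R^I$,
\begin{itemize}
\item $\psi_{E,u}$ vanishes on $Y$, and
\item for at least $2\ell$ sites $y\in Y$, it is nonzero at $k$ or more sites of $X(y)$.
\end{itemize}
The probability of this event is at most
\[
(1+|Y|st)\binom{\ell}{s}\theta_k^{\ell-s}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1:} We describe the dependence on the potential. Write $\psi_{E,u}(y)=\langle v_y(E),u\rangle$. For $y_1\geq a$, the entries of $v_y$ are polynomials in $E$ of degree at most $y_1-a$. Write $w=e_1+f$, and define the \emph{height} $h(x)=x_1-\langle x,f\rangle$, which is constant on lines in direction $w$. Exactly two neighbors of $x$ are higher than $x$, namely $x+e_1$ and $x-f=x+e_1-w$. Both have height $h(x)+1$. The eigenvalue equation at $x$ therefore reads
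\begin{equation}\label{eq:rec}
v_{x+e_1}+v_{x+e_1-w}=(E-V_x)v_x-\sum_{z\sim x,\ h(z)\le h(x)}v_z\qquad(x_1\ge a).
\end{equation}
By induction on $y_1$, the vector $v_y$ depends on $V_x$ only if either $h(x)\le h(y)-2$, or $x=y-e_1-iw$ for some $i\ge0$. Taking the alternating sum of~\eqref{eq:rec} over $X(y)$, we find for $y\in Y$ that
\begin{equation}\label{eq:sum}
v_y=\sum_{x\in X(y)}\pm V_xv_x+b_y .
\end{equation}
Here the signs are deterministic, and $b_y$ is a linear combination, with coefficients depending only on $E$, of $v_{y-Bw}$ and of vectors $v_z$ with $h(z)<h(y)$.

\textbf{Step 2:} We set up a filtration. List $Y$ as $y^1,\dots,y^n$ in order of nondecreasing height, with sites of equal height in order of nondecreasing first coordinate. Let $E^*$ be uniform on $[0,1]$ and independent of $V$. Let $\cG_i$ be generated by $E^*$ and by all $V_x$ with
\[
x\notin X(y^{i+1})\cup\dots\cup X(y^n).
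\]
A segment that comes after $X(y^i)$ is either higher than it, or of equal height and on a different line, or further ahead on the same line. By Step~1, $v_{y^i}$ is therefore $\cG_i$-measurable. For the same reason, $b_{y^i}$ and the vectors $v_x$ with $x\in X(y^i)$ are $\cG_{i-1}$-measurable. The variables $V_x$ with $x\in X(y^i)$ are independent of $\cG_{i-1}$.

\textbf{Step 3:} We treat a single energy. Let
\[
U_i(E)=\{u\in\R^I:\ \langle v_{y^j}(E),u\rangle=0\text{ for all }j\le i\}.
\]
Call the index $i$ \emph{active} at $E$ if at least $k$ of the vectors $v_x(E)$, $x\in X(y^i)$, are not orthogonal to $U_{i-1}(E)$. Call it \emph{idle} if it is active and $U_i(E)=U_{i-1}(E)$. Since $\dim U_0\le s$, at most $s$ active indices fail to be idle.

Let $E$ be $\cG_\tau$-measurable for a fixed $\tau$, and let $i>\tau$. Condition on $\cG_{i-1}$, which determines whether $i$ is active. If it is, some $u\in U_{i-1}(E)$ has $\langle v_x(E),u\rangle\ne0$ for at least $k$ sites $x\in X(y^i)$. For $i$ to be idle we need $\langle v_{y^i}(E),u\rangle=0$. By~\eqref{eq:sum} and~\eqref{eq:LO}, this has conditional probability at most $\theta_k$.

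If there are at least $\ell$ active indices after $\tau$, then at least $\ell-s$ of the first $\ell$ of them are idle. Take a union bound over which ones these are, and condition successively at the corresponding stopping times. This gives
\begin{equation}\label{eq:one}
\P(\text{at least }\ell\text{ indices }i>\tau\text{ are active at }E)\le\binom{\ell}{s}\theta_k^{\ell-s}.
\end{equation}

\textbf{Step 4:} We pass to all energies. Let $r_i(E)$ be the rank of $v_{y^1}(E),\dots,v_{y^i}(E)$, and let $r_i=\max_Er_i(E)$. The set $\cE_i=\{E:r_i(E)<r_i\}$ is $\cG_i$-measurable. It has at most $st$ elements, because they are all roots of one nonzero minor, whose degree is at most $st$. Also $\cE_0=\emptyset$. Almost surely, $E^*$ is not a root of any nonzero minor formed from the vectors $v_y$ with $y\in Y$ and $v_x$ with $x\in\bigcup_{y\in Y}X(y)$.

We claim that if $E\notin\cE_{i-1}$ and $i$ is active at $E$, then $i$ is active at $E^*$. Indeed, suppose that $v_x(E)$ is not orthogonal to $U_{i-1}(E)$. Then $v_{y^1},\dots,v_{y^{i-1}},v_x$ have rank $r_{i-1}+1$ at $E$, and hence also at $E^*$. As $r_{i-1}(E^*)\le r_{i-1}$, the vector $v_x(E^*)$ is not orthogonal to $U_{i-1}(E^*)$. This proves the claim.

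Now let $(E,u)$ witness the event in the lemma. Then $u\in U_n(E)$, so at least $2\ell$ indices are active at $E$. If $E$ lies in none of the sets $\cE_i$, all these indices are active at $E^*$. Otherwise, let $\tau$ be the first index with $E\in\cE_\tau$. Then either $\ell$ indices $i\le\tau$ are active at $E^*$, or $\ell$ indices $i>\tau$ are active at $E$. We apply~\eqref{eq:one} to $E^*$ with $\tau=0$, and to the $j$-th smallest element of $\cE_\tau$, when it exists, for each $1\le\tau\le n$ and $j\le st$. A union bound gives the result.
\end{proof}

\subsection{Delocalization}

\subsubsection{The size of the support}

For a solution $\psi$, write $N(R)=|\supp\psi\cap Q_R|$, and put $L=2\cdot8^d$. The main step is to show that a sparse support must grow faster than the volume.

\begin{lemma}\label{lem:growth}
There is $\rho_0=\rho_0(d,q)>0$ such that, with probability at least $1-R^Ce^{-q\sqrt R/128}$ for large $R$, no solution satisfies both
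\begin{equation}\label{eq:bad}
R/4\le N(R)\le\rho_0R^d\qquad\text{and}\qquad N(8R)\le L\,N(R).
\end{equation}
\end{lemma}

\begin{proof}
Fix the value $n$ of $N(R)$, and define
\[
\rho=n/R^d,\qquad s=\lceil2Ln/R\rceil,\qquad \ell=\lfloor n^{1-1/d}/8\rfloor .
\]
For large $R$ we have $s\le4Ln/R$ and $\ell\ge n^{1-1/d}/16\ge\sqrt R/32$. Hence $s/\ell\le\sigma:=64L\rho^{1/d}$. Choose $\rho_0$ so small that for all $\rho\le\rho_0$,
\begin{equation}\label{eq:rho}
\sigma\le\frac14,\qquad \sigma\log\frac e\sigma\le\frac q4,\qquad 2\sigma\log\frac{17^de}{\rho}\le\frac q4 .
\end{equation}

Suppose that $\psi$ satisfies~\eqref{eq:bad} with $N(R)=n$. By the pigeonhole principle there are $a\in[-2R+1,-R]$ and $b\in[R+1,2R]$ for which both of the sets
\[
I=\supp\psi\cap Q_{8R}\cap\{x_1\in\{a-1,a\}\},\qquad J=\supp\psi\cap Q_{8R}\cap\{x_1=b\}
\]
have at most $s$ elements. By Lemma~\ref{lem:LW}, in some direction $w$ at least $4\ell$ lines meet $\supp\psi\cap Q_R$.

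Put $B=b-a\leq 4R$. To each line in direction $w$ that meets $Q_R$, associate the site $y$ with $y_1=b$ such that $y-e_1$ lies on the line. The segment $X_{w,B}(y)$ contains all the points of the line that are in $Q_R$. These sites and segments lie in $Q_{4R}$, so on them $\psi$ agrees with $\psi_{E,u}$, where $E$ is the energy of $\psi$ and $u=\psi|_I$. Let $Y$ be the set of the associated sites that are not in $J$. Then $\psi$ vanishes on $Y$, and at least $4\ell-s\ge2\ell$ of the segments of $Y$ meet $\supp\psi$. So the event of Lemma~\ref{lem:central} occurs, with $k=1$ and $t=B$.

For fixed $n,a,b,w,I,J$, the set $Y$ is deterministic. By~\eqref{eq:rho}, the event has probability at most
\[
R^C(e\ell/s)^s(1-q)^{\ell-s}\le R^Ce^{q\ell/4}e^{-3q\ell/4}.
\]
Each of $I$ and $J$ is chosen among at most $2(17R)^{d-1}$ sites. By~\eqref{eq:rho} again, the number of pairs $(I,J)$ is at most
\[
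\Big(\frac{2e(17R)^{d-1}}{s}\Big)^{2s}\le\Big(\frac{17^de}{\rho}\Big)^{2s}\le e^{q\ell/4}.
\]
There are polynomially many choices of $n,a,b,w$. Since $\ell\ge\sqrt R/32$, a union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deloc}(a)]
Suppose that $\psi(x)\ne0$. By the equation at $x+e_1$, the solution is nonzero either at $x+e_1$ or at a neighbor of $x+e_1$ other than $x$. This new site has a larger first coordinate, and is within distance $2$ of $x$. Iterating this familiar cone argument (see~\cite{LZ}), we find that a solution which is not identically zero on $Q_r$ has $N(R)\ge R/4$ for all $R\ge2r$.

By the Borel--Cantelli lemma, almost surely there is $R_1\ge\max\{2r,1\}$ such that no solution satisfies~\eqref{eq:bad} for any $R\ge R_1$. Write $\rho(R)=N(R)/R^d$. For $R\ge R_1$, either $\rho(R)>\rho_0$ or $\rho(8R)>2\rho(R)$. In both cases
\[
\rho(8R)\ge\min\{2\rho(R),\ 8^{-d}\rho_0\}.
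\]
Since $\rho(R_1)\ge R_1^{-d}$, we have $\rho(8^jR_1)\ge8^{-d}\rho_0$ as soon as $2^j\ge R_1^d\rho_0$. As $N$ is nondecreasing, $\rho(R)\ge64^{-d}\rho_0$ for all $R\ge R_0$, where $R_0$ depends only on $R_1$ and $\rho_0$. This proves the claim with $c=192^{-d}\rho_0$.
\end{proof}

\subsubsection{Exposed zeros}

Here the Cauchy data need not be sparse. To outnumber them, we use zeros from many layers at once.

\begin{proof}[Proof of Theorem~\ref{thm:deloc}(b)]
Let $a=-2R$, and let $I$ consist of all the sites of $Q_{5R}$ in the layers $a-1$ and $a$. Then $|I|\le s:=2(11R)^{d-1}$. Recall that $B=2\lceil\eps R\rceil$, which is less than $R$ for large $R$. A solution $\psi$ with energy $E$ agrees with $\psi_{E,\psi|_I}$ on $Q_R$ and on the segments of all sites of $Q_R$.

For a residue $i$ modulo $B$, let $Y_i=\{y\in Q_R:y_1\equiv i\}$. In any fixed direction, the segments of the sites of $Y_i$ are pairwise disjoint. Put
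\[
n=2|Q_R|/B,\qquad \ell=\lfloor\gamma n/(4d)\rfloor .
\]
For large $R$ we have $|Y_i|\le n$, $n\ge R^{d-1}/\eps$ and $\ell\ge\gamma n/(8d)$. Choose $\eps\leq 1/16$, depending only on $\gamma$ and $d$, so small that $\ell\ge2s$. Choose $k$ so large that
\[
2\,(4de/\gamma)^2\,\theta_k^{1/2}\le e^{-1}.
\]

Suppose that some solution has more than $\gamma|Q_R|$ zeros in $Q_R$ that are exposed to its support. Then for some direction $w$ and residue $i$, more than $\gamma|Q_R|/(dB)\ge2\ell$ of these zeros lie in $Y_i$ and are exposed through $w$. Let $Y$ consist of $2\ell$ of them. The event of Lemma~\ref{lem:central} occurs for this $Y$, with $t=3R$. There are at most $(en/2\ell)^{2\ell}\le(4de/\gamma)^{2\ell}$ choices of $Y\subset Y_i$. So the total probability is at most
\[
R^C\,(4de/\gamma)^{2\ell}\,2^\ell\,\theta_k^{\ell/2}\le R^Ce^{-\ell}.
\]
Since $\ell\ge R$, this is summable, and the Borel--Cantelli lemma completes the proof.
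\end{proof}

\appendix

\section{Properties of the spectral density matrix}\label{app}

We prove the four parts of Proposition~\ref{prop:basic} in order.

\medskip\noindent\textbf{Part 1.} The measures $\mu_{xy}$ are real, symmetric in $x$ and $y$, and absolutely continuous with respect to $\mu$. By the differentiation theorem along dyadic intervals, $M_{xy}$ exists $\mu$-almost everywhere and equals $d\mu_{xy}/d\mu$. By the same theorem, the set where $2^n\mu(I_n(E))\to\infty$ is Lebesgue-null and carries $\mu_s$.

For each Borel set $\Delta$, the matrix $(\mu_{xy}(\Delta))$ is positive semidefinite and $\sum_x\pi_x\mu_{xx}(\Delta)=\mu(\Delta)$. For bounded $\Delta$ we also have
\[
\int_\Delta E\,d\mu_{xy}=\langle H\delta_x,\one_\Delta(H)\delta_y\rangle=\sum_{z\sim x}\mu_{zy}(\Delta)+V_x\,\mu_{xy}(\Delta).
\]
So the third condition of Definition~\ref{def:sing} holds $\mu$-almost everywhere, and $\mu_s=\mu|_\Sigma$.

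The finitely supported functions form a core for $H$, whatever the potential. Hence $V\mapsto H$ is continuous from the product topology to strong resolvent convergence. It follows that $V\mapsto\int g\,d\mu_{xy}$ is continuous for bounded continuous $g$. By the monotone class theorem, $V\mapsto\int g(V,E)\,d\mu_{xy}(E)$ is Borel for every bounded Borel $g$. This gives all the measurability statements, since weak and strong measurability coincide in a separable Hilbert space.

\medskip\noindent\textbf{Part 2.} If $m=1$, then $M_{xy}=\varphi_x\varphi_y$ for a real function $\varphi=\varphi(E)$. We make $\varphi$ Borel by requiring its first nonzero coordinate, in a fixed enumeration of $\Z^d$, to be positive. For finitely many bounded Borel functions $g_x$, consider the map
\[
\sum_xg_x(H)\one_\Sigma(H)\delta_x\longmapsto\sum_xg_x\varphi_x .
\]
It extends to an isometry from the singular subspace into $L^2(\mu_s)$, which intertwines bounded functions of $H$ with multiplication operators. Its range is invariant under these operators, so it has the form $L^2(\mu_s|_\Delta)$ for some Borel set $\Delta$. The function $\one_\Delta$ is cyclic in this space.

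\medskip\noindent\textbf{Part 3.} Write $M_{xy}=\langle p_x,p_y\rangle$ for vectors $p_x$ in a real Hilbert space. The elements of $F$ are the functions $x\mapsto\langle p_x,p\rangle$, with $p$ in the linear span of the $p_y$. This span has dimension $m$. The matrix $M^x$ is the Gram matrix of the projections of the $p_y$ onto $p_x^\perp$. The statements about $S$, $S^x$ and the rank follow.

If $m\ge2$, choose $y,z$ with $p_y,p_z$ linearly independent. Let $\lambda>0$ be the smaller eigenvalue of their $2\times2$ Gram matrix. The corresponding block of $M^x$ is positive semidefinite, and it differs from this Gram matrix by a matrix of rank at most one. Testing on a unit vector in the kernel of the difference gives $M^x_{yy}+M^x_{zz}\ge\lambda$. Hence $\kappa\ge\lambda\min\{\pi_y,\pi_z\}>0$.

\medskip\noindent\textbf{Part 4.} We have $P_x\delta_y=g_y(H)\delta_x$ for some $g_y\in L^2(\mu_{xx})$. Pairing with spectral projections of $\delta_x$ shows that $g_y=d\mu_{xy}/d\mu_{xx}$, which equals $M_{xy}/M_{xx}$ almost everywhere on $\Delta$. Since $P_x$ commutes with $\one_\Delta(H)$,
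\[
\langle\delta_y,P_x\one_\Delta(H)\delta_z\rangle=\int_\Delta g_yg_z\,d\mu_{xx}=\int_\Delta\frac{M_{yx}M_{xz}}{M_{xx}}\,d\mu .
\]
Subtracting this from $\mu_{yz}(\Delta)$ gives the formula.

\end{document}
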